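\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]

\def\R{\mathbb{R}}
\def\E{{\sf E}}
\def\Pr{{\sf P}}
\def\eps{\varepsilon}
\def\N{{\cal N}}
\def\HH{{\cal H}}
\def\Var{{\sf Var}}
\def\Cov{{\sf Cov}}
\def\poly{{\sf poly}}
\def\tr{{\sf tr}}

\title{\Large\bf A Polynomial Algorithm for the Spectral Gap of a Convex Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully polynomial randomized approximation scheme for the Poincar\'e constant of any logconcave density given by an evaluation oracle. In particular, the first nonzero Neumann eigenvalue of a convex body in $\R^n$ can be computed to relative error $\eps$ in time polynomial in $n$ and $1/\eps$. To our knowledge, the best previous guarantee in polynomial time is the constant factor that follows from the recent proof of the KLS conjecture. The algorithm is a Rayleigh--Ritz method with two main ingredients: a kernel built from couplings of the Langevin diffusion, and a non-logconcave reweighting that reaches the exponentially rare regions where the eigenfunction may live.
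\end{abstract}

\section{Introduction}

Since the work of Dyer, Frieze and Kannan \cite{DFK91}, the volume of a convex body has been computable to any relative error in randomized polynomial time. The same is now true of the integral and the covariance matrix of a logconcave function \cite{LV06,LV07}. The speed of these algorithms is governed by another basic quantity, the \emph{spectral gap} of a probability measure $\mu$ on $\R^n$:
\[
\lambda(\mu)=\inf_h \frac{\E_\mu\|\nabla h\|^2}{\Var_\mu(h)},
\]
where $h$ ranges over locally Lipschitz functions of finite positive variance. Its reciprocal is the Poincar\'e constant of $\mu$, and also the relaxation time of the Langevin diffusion. For the uniform measure on a convex body, $\lambda$ is the first nonzero eigenvalue of the Neumann Laplacian.

Kannan, Lov\'asz and Simonovits \cite{KLS95} conjectured that for logconcave $\mu$, linear functions attain the infimum up to an absolute constant. The conjecture was recently proved \cite{BKL26,BK26,SZ26}; see \cite{Mil26} for a short proof and explicit constants. As a result, the largest eigenvalue of the covariance matrix approximates $1/\lambda$ within a constant factor. This route cannot give an approximation scheme, since the ratio of the two quantities is $1$ for a Gaussian and $4$ for an exponential distribution.

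Can the gap, like the volume, be approximated arbitrarily well? There are two obstacles. The first is cancellation. The eigenfunction changes sign, and it is not clear which test functions approximate it. If we try to isolate it by running the diffusion, then separating $\lambda$ from $(1+\eps)\lambda$ takes time about $1/(\eps\lambda)$, by which point correlations have decayed to $e^{-1/\eps}$. The second obstacle is that the gap depends on exponentially rare regions. The density proportional to $e^{-x}$ on $[0,a]$ has gap $1/4+\pi^2/a^2$. Doubling $a$ changes the gap by $\Theta(a^{-2})$ but moves the measure by at most $e^{-a}$ in total variation. So even for $n=1$, an estimator that sees only independent samples needs $\exp(\Omega(\eps^{-1/2}))$ of them.

The closest earlier work is by Pillaud-Vivien, Bach, Leli\`evre, Rudi and Stoltz \cite{PBLRS20}. They optimize the Rayleigh quotient over a reproducing kernel Hilbert space, using independent samples, and prove consistency. By the example above, no estimator of that kind is fully polynomial. Qin, Hobert and Khare \cite{QHK19} bound the gap of a trace-class Markov operator by Monte Carlo estimates of its power sums. Estimators for general finite chains use trajectories longer than the number of states \cite{LP16}, and estimating the mixing time of a succinctly described chain is hard in general \cite{BBM11}. For the Dirichlet problem, where the ground state is positive, Lee \cite{Lee25} gave a polynomial-time quantum algorithm for the lowest eigenvalue of a polytope.

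In this paper we solve the problem for all logconcave densities. Let $B_n$ be the unit ball. For an integrable logconcave function $f$, let $\pi_f$ be the probability measure with density proportional to $f$. A \emph{guarantee} for $f$ consists of a point $x_0$ and numbers $b\ge 0$, $0<r\le R_0$ such that $f\ge e^{-b}\sup f$ on $x_0+rB_n$ and $\E_{\pi_f}\|x-x_0\|^2\le R_0^2$. Its \emph{size} is $\ell=1+b+\ln(R_0/r)$.

\begin{problem}[Spectral Gap]
Given an evaluation oracle and a guarantee for a logconcave function $f$ on $\R^n$, and $\eps\in(0,1)$, find a number between $(1-\eps)\lambda(\pi_f)$ and $(1+\eps)\lambda(\pi_f)$.
\end{problem}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that solves the Spectral Gap problem with probability at least $1-p$, using $\poly(n,\ell,1/\eps)\log(2/p)$ oracle calls and arithmetic operations.
\end{theorem}

\begin{corollary}
Let $K\subseteq\R^n$ be a convex body given by a membership oracle, with $rB_n\subseteq K\subseteq R_0B_n$. The first nonzero Neumann eigenvalue of $K$ can be approximated to relative error $\eps$ in randomized time $\poly(n,\log(R_0/r),1/\eps)$.
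\end{corollary}

We assume no smoothness, no symmetry, and no separation between $\lambda$ and the rest of the spectrum. The proof does not use the KLS theorem. The degree of the polynomial is large, and we have not tried to reduce it.

The core of the algorithm is a test for Gaussian-smoothed measures. Call $\mu$ \emph{$N$-regular} if $n\le N$ and $\mu=\pi_0*\N(0,\sigma^2I)$, where $1/N\le\sigma\le1$ and $\pi_0$ is a logconcave density supported in $NB_n$. For $y\in\R^n$, let $\pi_y$ be the density proportional to $\pi_0(x)e^{-\|x-y\|^2/(2\sigma^2)}$. (The symbol $\pi_0$ always denotes the unweighted density.)

\begin{theorem}\label{thm:test}
Let $\mu$ be $N$-regular and let $\eta=1/(C_0N)$, where $C_0$ is a large absolute constant. Suppose that $\lambda(\mu)\ge1+\eta$. Given samplers for $\pi_0$ and the densities $\pi_y$, there is a $\poly(N)$-time algorithm that, with probability at least $9/10$, answers {\sc small} if $\lambda(\mu)\le1+3\eta$ and {\sc large} if $\lambda(\mu)\ge1+4\eta$.
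\end{theorem}

\section{Overview of results and techniques}

We truncate the input, smooth it with a Gaussian, and then dilate it in small steps, applying Theorem \ref{thm:test} after each step. The answer {\sc large} certifies the hypothesis needed for the next step. So the main task is to analyze the test, where we may think of $\lambda$ as slightly larger than $1$.

\subsection{Outline of the kernel and its analysis}

Let $\varphi$ be the first eigenfunction. We construct vectors $\psi_x$ in a Hilbert space so that $\varphi(x)\approx\langle\psi_x,\Phi\rangle$ for one vector $\Phi$ of polynomial norm. To do so, run two copies of the diffusion with the same noise, one from $x$ and one stationary. After time $\ln N$ they are at some distance $\Delta_x$, whose mean we call the \emph{depth} $d(x)$. For a typical $x$ the depth is $O(1)$, however large the initial distance was.

Next we steer the first copy into the second over a time $s$. This expresses $\varphi(x)$ as an average of $\varphi$ along the stationary copy, with a likelihood ratio as weight. The weight is $\psi_x$, and the values of $\varphi$ along the stationary copy form $\Phi$. Steering costs a factor $e^{\Delta_x^2/(4s)}$ in norm, and waiting costs $e^{s}$. At the best choice $s=\Delta_x/2$ the total is $e^{\Delta_x}$, so $\|\psi_x\|\le\poly(N)e^{d(x)}$. The algorithm never sees $\Phi$. It needs only the inner products $\langle\psi_x,\psi_{x'}\rangle$, which turn out to be expectations of nonnegative random variables that can be simulated.

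The steering is the coupling by change of measure of Arnaudon, Thalmaier and Wang \cite{ATW06}, introduced to prove Wang's Harnack inequality \cite{Wang97}. Here we use its likelihood ratio as the feature map of a kernel method like that of \cite{PBLRS20}.

\subsection{Outline of the reweighting and its analysis}

Since $\|\psi_x\|$ is exponential in the depth, samples from $\mu$ would give estimates of huge variance. We sample instead from a measure $\nu$ with density roughly $e^{2d(x)}$ with respect to $\mu$, in the manner of umbrella sampling \cite{TV77}. This measure need not be logconcave. However, a Poincar\'e inequality survives a tilt by $e^{2d}$, with $d$ $1$-Lipschitz, as long as $\lambda>1$. The exponent needed for the kernel is thus exactly the exponent that isoperimetry allows. The margin $\lambda\ge1+\eta$ is enough to make $\nu$ rapidly mixing, with $\mu$ as a warm start.

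\subsection{Preliminaries}

We write $C,c$ for positive absolute constants. Real arithmetic, elementary functions and Gaussian random numbers have unit cost. We use three known results.

\begin{theorem}[\cite{LV06,LV07}]\label{thm:LV}
Given an evaluation oracle for a logconcave $f$ and a guarantee of size $\ell$, one can sample $\pi_f$ within total variation distance $\delta$ in time $\poly(n,\ell,\log(1/\delta))$.
\end{theorem}

Those papers phrase the guarantee in terms of level sets. Ours implies theirs, with logarithmic parameters of size $\poly(n,\ell)$.

\begin{theorem}[\cite{BL97}]\label{thm:BL}
If $\lambda=\lambda(\mu)>1$ and $h$ is $1$-Lipschitz, then
$\E_\mu e^{2(h-\E_\mu h)}\le(\sqrt\lambda+1)/(\sqrt\lambda-1)$.
\end{theorem}

\begin{theorem}[\cite{KP21}]\label{thm:KP}
If $\mu_0$ is logconcave and $\mu=\mu_0*\N(0,\sigma^2I)$, then
$1/\lambda(\mu_0)\le1/\lambda(\mu)\le1/\lambda(\mu_0)+\sigma^2$.
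\end{theorem}

Until Section \ref{sec:reduction}, $\mu=e^{-V}dx$ is $N$-regular and $\lambda=\lambda(\mu)\ge1+\eta$. The potential $V$ is smooth, and differentiation gives
\begin{equation}\label{eq:V}
\nabla V(y)=\frac{y-\E_{\pi_y}x}{\sigma^2},\qquad H(y):=\nabla^2V(y)=\frac{\sigma^2I-\Cov(\pi_y)}{\sigma^4}.
\end{equation}
When the input is a convex body, $\pi_y$ is a Gaussian restricted to a convex set. As in the sampling algorithm of Cousins and Vempala for such measures \cite{CV14}, the Gaussian factor bounds the variance in every direction. We need the strict form of this bound. A one-dimensional marginal of $\pi_y$ is the image of $\N(0,\sigma^2)$ under a $1$-Lipschitz map \cite{Caf00}. This map is bounded, so the variance is less than $\sigma^2$. Hence $0\prec H\preceq\sigma^{-2}I$ everywhere. From the definition of $\mu$ we also have
\begin{equation}\label{eq:tails}
\mu(3NB_n)\ge1/2,\qquad \E_\mu e^{10\|x\|}\le e^{CN}.
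\end{equation}

The Langevin diffusion is $dX_t=-\nabla V(X_t)\,dt+\sqrt2\,dB_t$. We denote its semigroup by $P_t$ and its generator by $L=\Delta-\nabla V\cdot\nabla$. The generator is essentially self-adjoint on smooth compactly supported functions in $L^2(\mu)$. Its spectrum is discrete, because $\|\nabla V\|^2/4-\Delta V/2\to\infty$ at infinity \cite[Corollaries 3.2.2 and 4.10.9]{BGL14}. Since $V$ is convex, the distance between two solutions driven by the same Brownian motion never increases.

We call a computation \emph{efficient} if for every $\delta$, on input points of norm at most $1/\delta$, it takes time $\poly(N,1/\delta)$ and has error at most $\delta$ with probability at least $1-\delta$. For sampling, the error is total variation distance. The samplers in Theorem \ref{thm:test} are assumed to be efficient in this sense.

\section{Algorithm}\label{sec:alg}

Let $t_0=\ln N$ and $T=C_0N=1/\eta$. Take a Brownian motion $B$ on $[-t_0,\infty)$ and an independent point $\zeta\sim\mu$, on a probability space $\Omega$. Let $X^x_t$ be the diffusion driven by $B$ and started from $x$ at time $-t_0$. Let $Z_t=X^\zeta_t$, which is stationary.

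\paragraph{Depth.} With $\xi\sim\N(0,I)$, define
\[
\Delta_x=\|X^x_0-Z_0\|,\qquad d(x)=\E\Delta_x,\qquad D(x)=\E\, d(x+\xi/\sqrt n),\qquad g=e^{D}.
\]
Both $d$ and its smoothing $D$ are nonnegative and $1$-Lipschitz. Moreover $|D-d|\le1$ and $\|\nabla^2D\|\le\sqrt n$. Set $\Gamma=\E_\mu g^2$ and $d\nu=g^2\,d\mu/\Gamma$.

\paragraph{Steering.} Given a starting point $Y_0$ and a duration $s>0$, define for $0\le t<s$
\begin{equation}\label{eq:steer}
dY_t=-\big(\nabla V(Y_t)+u_t\big)dt+\sqrt2\,dB_t,\qquad u_t=\frac{Y_t-Z_t}{s-t},
\end{equation}
and let
\[
w=\exp\Big(\frac1{\sqrt2}\int_0^su_t\cdot dB_t-\frac14\int_0^s\|u_t\|^2dt\Big).
\]
We write $w_{x,s}$ for this weight when $Y_0=X_0^x$.

\paragraph{Features.} Let $\HH=L^2([1,T]\times\Omega)$, with Lebesgue measure on $[1,T]$. Let $E_{x,s}$ be the event $\Delta_x/2+1\le s\le\Delta_x/2+2$. The \emph{feature} of $x$ is the vector $\psi_x\in\HH$ given by
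\[
\psi_x(s)=\frac{e^s\,w_{x,s}\,\mathbf 1(E_{x,s})}{g(\zeta)}.
\]
For $v,v'\in\HH$, let $v\odot v'=(v\otimes v'+v'\otimes v)/2$, a self-adjoint operator on $\HH$.

The test appears in Figure \ref{fig:test}. The operator $S$ has finite rank, and its largest eigenvalue is computed from inner products of features. The full algorithm appears in Figure \ref{fig:main}.

\begin{figure}[ht]
\fbox{\parbox{0.97\textwidth}{
{\bf GapTest}$(\mu,N)$: $N$-regular measure $\mu$ with $\lambda(\mu)\ge1+\eta$.

\medskip
{\bf Initialize:} $\theta=e^{-1-4\eta}$, $\gamma=\eta^3/(120e^{17}N^4)$, $m=\lceil CN^{64}/\gamma^2\rceil$.
\begin{enumerate}
\item For $i=1,\dots,m$, independently: draw $x_i\sim\nu$, run the diffusion from $x_i$ for unit time to get $y_i$, and draw $z_i\sim\mu$.
\item Estimate, within $\gamma/8$, the value of $\sup_{\|h\|\le1}\langle h,Sh\rangle$, where
\[
S=\frac1m\sum_{i=1}^m\frac{\psi_{x_i}\odot(\psi_{y_i}-\psi_{z_i}-\theta\psi_{x_i})}{g(x_i)^2}.
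\]
\item Return {\sc small} if the estimate exceeds $\gamma/2$, and {\sc large} otherwise.
\end{enumerate}}}
\caption{The gap test}\label{fig:test}
\end{figure}

\begin{figure}[ht]
\fbox{\parbox{0.97\textwidth}{
{\bf SpectralGap}$(f,\eps)$: logconcave function $f$, error parameter $\eps$.

\medskip
{\bf Initialize:} Translate and dilate $f$ so that its mean is near $0$ and $1\le\|\Cov(\pi_f)\|\le2$. Set $R=Cn^3/\eps^2$, $N=2R$ and $a^2=c/n$. Let $\mu_*$ be the restriction of $\pi_f$ to $RB_n$, normalized and convolved with $\N(0,(\eps/8)I)$.

\medskip
{\bf Search:} While $a^2\le2$:
\begin{enumerate}
\item Run {\bf GapTest} $O(\log N)$ times on the law of $aX$, where $X\sim\mu_*$.
\item If the majority answer is {\sc small}, return $a^2$, rescaled to the original units.
\item Otherwise set $a^2\leftarrow(1+\eta)a^2$.
\end{enumerate}}}
\caption{The spectral gap algorithm}\label{fig:main}
\end{figure}

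\section{Isoperimetry}

We first show that the gap forces diffusions with common noise to contract on average. The proof compares the Witten Laplacians on $1$-forms and $2$-forms. This is a classical device; see \cite{HS94} for these operators and \cite{GS04} for such comparisons on convex domains.

\begin{lemma}\label{lem:contract}
Let $J_t$ be the Jacobian, with respect to the starting point, of the diffusion run for time $t$. If the starting point has law $\mu$, then $\E\|J_t\|_{HS}^2\le ne^{-\lambda t}$.
\end{lemma}

\begin{proof}
We claim that $-L+H\succeq\lambda$ on vector fields in $L^2(\mu;\R^n)$. As $H$ is bounded, this operator has discrete spectrum. Let $\alpha$ be its lowest eigenvalue and $v$ a corresponding eigenfield. Then $v$ is smooth, its gradient is in $L^2(\mu)$, and $\alpha>0$ because $H\succ0$.

Put $\omega_{ij}=\partial_iv_j-\partial_jv_i$. Differentiate $-Lv+Hv=\alpha v$ and antisymmetrize. The third derivatives of $V$ cancel, leaving
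\[
-L\omega+H\omega+\omega H=\alpha\omega.
\]
Thus $\omega$ and $L\omega$ are in $L^2(\mu)$, so $\omega$ is in the domain of $L$. Take the inner product with $\omega$. The definition of $\alpha$, applied to each column, gives $\langle\omega,(-L+H)\omega\rangle\ge\alpha\|\omega\|^2$. Therefore $\E_\mu\tr(\omega H\omega^T)\le0$, which forces $\omega=0$.

So $v=\nabla F$, and $F\in L^2(\mu)$ by the Poincar\'e inequality. The equation for $v$ says that $\nabla(LF+\alpha F)=0$. After adding a constant, $F$ is a nonconstant eigenfunction of $-L$ with eigenvalue $\alpha$. Hence $\alpha\ge\lambda$, as claimed.

Now $\frac{d}{dt}J_t=-H(X_t)J_t$. By the Feynman--Kac formula, $U\mapsto\E[J_t^TU(X_t)J_t\mid X_0=\cdot\,]$ is the semigroup on matrix fields generated by $U\mapsto LU-HU-UH$. This generator is self-adjoint. It is at most $-\lambda$, by the claim applied to each column and because $\langle U,UH\rangle\ge0$. Taking $U=I$ and pairing with $I$ proves the lemma.
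\end{proof}

\begin{lemma}\label{lem:depth}
We have $\E_\mu D\le5/2$ and $\Gamma\le6e^5/\eta$. Moreover, for all $x$ and $z$,
\begin{equation}\label{eq:moment}
\E\left[\Big(\frac{e^{\Delta_x}}{g(x)g(\zeta)}\Big)^4\,\Big|\,\zeta=z\right]\le e^8N^{64}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $B$ and apply the Poincar\'e inequality to each coordinate of $x\mapsto X_0^x$. Averaging over $B$ and using Lemma \ref{lem:contract}, we get for $x\sim\mu$ that
\[
\E\Delta_x^2\le\frac2\lambda\,ne^{-\lambda t_0}\le2.
\]
So $\E_\mu D\le\sqrt2+1\le5/2$. Theorem \ref{thm:BL} with $\lambda\ge1+\eta$ gives the bound on $\Gamma$.

For (\ref{eq:moment}), the triangle inequality through an independent stationary starting point gives
\[
\E\|X_0^x-X_0^z\|\le d(x)+d(z)\le D(x)+D(z)+2.
\]
If we add a path $h$ to $B$, convexity of $V$ shows that $X_0^x$ moves by at most $\sqrt2\int\|h'\|\le\sqrt{2t_0}\,\|h'\|_{L^2}$. The same holds for $X_0^z$. So $F=\|X_0^x-X_0^z\|$ is $\sqrt{8t_0}$-Lipschitz in the Cameron--Martin norm. Gaussian concentration gives $\E e^{4(F-\E F)}\le e^{64t_0}=N^{64}$.
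\end{proof}

The next theorem is an instance of the stability of Poincar\'e inequalities under Lipschitz perturbation (see \cite{CG22}). The exact threshold matters to us, so we give the proof.

\begin{theorem}\label{thm:iso}
$\lambda(\nu)\ge(\sqrt\lambda-1)^2\ge\eta^2/9$.
\end{theorem}

\begin{proof}
Let $h$ be smooth and compactly supported. Choose a constant $\beta$ so that $F=(h-\beta)g$ has mean zero under $\mu$. Since $\|\nabla g\|\le g$, we have, with norms in $L^2(\mu)$,
\[
\sqrt\lambda\,\|F\|\le\|\nabla F\|\le\|g\nabla h\|+\|F\|.
\]
Thus $(\sqrt\lambda-1)^2\,\E_\nu(h-\beta)^2\le\E_\nu\|\nabla h\|^2$, and $\E_\nu(h-\beta)^2\ge\Var_\nu(h)$.
\end{proof}

\section{Sampling}

This section shows how to simulate the diffusion and how to sample from $\nu$.

\subsection{Simulating the diffusion}

We use the following stability estimate. Let $x_t$ solve a stochastic differential equation with additive Brownian noise and drift $b$, where
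\[
\langle b(t,x)-b(t,y),x-y\rangle\le\beta(t)\|x-y\|^2,\qquad\beta\ge0.
\]
Let $\hat x_t$ be the continuous interpolation of an Euler scheme with the same noise and an approximate drift. Let $r_t$ be the distance between $b(t,\hat x_t)$ and the drift that the scheme uses at time $t$. The noise cancels in $x_t-\hat x_t$, so Gronwall's inequality gives
\begin{equation}\label{eq:euler}
\sup_t\|x_t-\hat x_t\|\le e^{\int\beta}\Big(\|x_0-\hat x_0\|+\int r_t\,dt\Big).
\end{equation}

\begin{lemma}\label{lem:sim}
The following are efficient: (a) sampling $\mu$ and evaluating $\nabla V$; (b) simulating the diffusion from $x$ for time at most $T$, with error measured uniformly along the path; (c) evaluating $D(x)$ and $\nabla D(x)$. In (b) and (c), it suffices to know $x$ within distance $1/\poly(N,1/\delta)$.
\end{lemma}

\begin{proof}
(a) To sample $\mu$, add Gaussian noise to a sample of $\pi_0$. By (\ref{eq:V}), we can estimate $\nabla V(y)$ by averaging samples of $\pi_y$, which lie in $NB_n$.

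(b) Apply (\ref{eq:euler}) with $\beta=0$ and step size $\tau$. The drift is $-x/\sigma^2$ plus a vector of norm at most $N^3$. So the exact path stays in a ball of radius $\poly(N,1/\delta)$, except with probability $\delta/3$. The scheme stays in a slightly larger ball for as long as its error is at most $1$.

For $\tau=1/\poly(N,1/\delta)$ small enough, the Brownian motion oscillates by at most $\tau^{1/3}$ in every step, except with probability $\delta/3$. By (a) and a union bound, we can make all gradient estimates accurate within $\tau$, except with probability $\delta/3$. As $\nabla V$ is $N^2$-Lipschitz, we then have $r_t\le\poly(N,1/\delta)\,\tau^{1/3}$, where the polynomial does not depend on $\tau$. Taking $\tau$ small enough proves (b).

(c) We have $D(x)=\E\Delta_{x+\xi/\sqrt n}$ and $\nabla D(x)=\sqrt n\,\E[\xi\,\Delta_{x+\xi/\sqrt n}]$. These random variables can be simulated by (b). Their second moments are $\poly(N,1/\delta)$, because $\Delta_x\le\|x-\zeta\|$. Clip the simulated values at a polynomial level and average. Clipping at level $M$ changes the mean by at most the second moment divided by $M$, and it limits the effect of a failed simulation to $2M$.
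\end{proof}

\subsection{Sampling from a warm start}

\begin{lemma}\label{lem:nu}
Sampling $\nu$ is efficient.
\end{lemma}

\begin{proof}
Consider the Langevin diffusion with potential $V-2D$, started from $\mu$. Since $g\ge1$, we have $d\mu/d\nu\le\Gamma$. By Theorem \ref{thm:iso}, the law at time $t$ is within total variation distance $\sqrt\Gamma e^{-\eta^2t/9}$ of $\nu$. So time $t=O(\eta^{-2}\log(N/\delta))$ suffices.

Run the Euler scheme with step $\tau\le\sigma^2$ and the estimates of Lemma \ref{lem:sim}, projecting each estimate of $\nabla D$ onto $B_n$. Both the true and the estimated drift equal $-x/\sigma^2$ plus a vector of norm $\poly(N)$. Hence the iterates have second moments $\poly(N)$, and the estimation errors are always bounded by $\poly(N)$. So we can make their mean square at most $\tau$ in time $\poly(N,1/\tau)$. The true drift is $\poly(N)$-Lipschitz, and therefore $\E r_t^2\le\poly(N)\tau$.

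By Girsanov's theorem, as in \cite{Dal17}, the relative entropy of the scheme with respect to the diffusion is at most $\frac14\int\E r_t^2\,dt$. Pinsker's inequality completes the proof, with $\tau=1/\poly(N,1/\delta)$.
\end{proof}

\section{Analysis of the gap algorithm}

The proof of Theorem \ref{thm:main} has four parts:
\begin{enumerate}
\item The features represent the eigenfunction.
\item Their inner products can be estimated.
\item The test is correct.
\item Truncation and smoothing barely change the gap.
\end{enumerate}

\subsection{Representing the eigenfunction}

\begin{lemma}\label{lem:steer}
In (\ref{eq:steer}), condition on $Y_0$ and $Z_0$, and let $\Delta=\|Y_0-Z_0\|$. Then $\|u_t\|\le\Delta/s$ and $\E w^2\le e^{\Delta^2/(2s)}$. Moreover, $\E[w\,h(Z_s)]=P_sh(Y_0)$ whenever $\E h(Z_s)^2<\infty$.
\end{lemma}

\begin{proof}
By convexity of $V$, we have $\frac{d}{dt}\|Y_t-Z_t\|\le-\|Y_t-Z_t\|/(s-t)$. So $\|Y_t-Z_t\|\le\Delta(s-t)/s$. This bounds $u_t$ and shows that $Y_s=Z_s$. The variable $w^2$ is an exponential martingale of mean $1$ times $\exp(\frac12\int\|u_t\|^2dt)$, which gives the second claim. By Girsanov's theorem, $Y$ is a Langevin diffusion under the measure $w\,d\Pr$. Hence $\E[w\,h(Z_s)]=\E[w\,h(Y_s)]=P_sh(Y_0)$.
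\end{proof}

\begin{corollary}\label{cor:norm}
For every $x$, we have $\|\psi_x\|\le e^6N^{16}g(x)$.
\end{corollary}

\begin{proof}
On $E_{x,s}$ we have $\Delta_x\le2s$, so the conditional second moment of $w_{x,s}$ is at most $e^{2s}$. Also $4s\le2\Delta_x+8$, and the values of $s$ for which $E_{x,s}$ holds form a set of length at most $1$. By (\ref{eq:moment}),
\[
\|\psi_x\|^2\le e^8\,\E\big[e^{2\Delta_x}/g(\zeta)^2\big]\le e^{12}N^{32}g(x)^2.\qedhere
\]
\end{proof}

For $h\in\HH$, define the function $(\Psi h)(x)=\langle\psi_x,h\rangle$. It lies in $L^2(\mu)$, because $\Gamma$ is finite.

\begin{lemma}\label{lem:rep}
Suppose $\lambda\le1+3\eta$. Let $-L\varphi=\lambda\varphi$, with $\E_\mu\varphi^2=1$. Then there is $\Phi\in\HH$ such that
\[
\|\Phi\|^2\le e^{12}TN^4\qquad\text{and}\qquad\|\Psi\Phi-\varphi\|_{L^2(\mu)}\le\eta/1000.
\]
\end{lemma}

\begin{proof}
Let $c_0=\E_\mu(1/g)$. Jensen's inequality and Lemma \ref{lem:depth} give $c_0\ge e^{-3}$. Define
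\[
\Phi(s)=c_0^{-1}e^{\lambda t_0+(\lambda-1)s}\varphi(Z_s).
\]
The norm bound follows from $Z_s\sim\mu$, $\lambda\le2$ and $(\lambda-1)T\le3$.

Condition on everything up to time $0$, which determines $E_{x,s}$. By Lemma \ref{lem:steer}, the conditional mean of $w_{x,s}\varphi(Z_s)$ is $e^{-\lambda s}\varphi(X_0^x)$. Integrating over $s$,
\[
(\Psi\Phi)(x)=c_0^{-1}e^{\lambda t_0}\,\E\big[\chi(\Delta_x)\varphi(X_0^x)/g(\zeta)\big],
\]
where $\chi(\Delta)$ is the length of $[\Delta/2+1,\Delta/2+2]\cap[1,T]$. If we replace $\chi$ by $1$, the right side becomes $\varphi(x)$, since $\zeta$ is independent of $X_0^x$. Now $0\le\chi\le1$, and $\chi(\Delta)=1$ for $\Delta\le2T-4$. Take $x\sim\mu$, so that $X_0^x\sim\mu$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:err}
\|\Psi\Phi-\varphi\|_{L^2(\mu)}^2\le e^6N^4\,\Pr(\Delta_x>2T-4)^{1/2}\,(\E_\mu\varphi^4)^{1/2}.
\end{equation}
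Since $\Delta_x\le\|x\|+\|\zeta\|$, the probability is at most $e^{CN-2T}$ by (\ref{eq:tails}).

To bound the fourth moment, fix $y$ and put $s=\|y\|+3N$. For $z\in3NB_n$, apply Lemma \ref{lem:steer} with $Y_0=y$ and $Z_0=z$. By Cauchy--Schwarz,
\[
e^{-2\lambda s}\varphi(y)^2\le e^{s/2}\,P_s(\varphi^2)(z).
\]
Averaging over $z\in3NB_n$ with respect to $\mu$ gives $\varphi(y)^2\le2e^{5(\|y\|+3N)}$. So $\E_\mu\varphi^4\le e^{CN}$ by (\ref{eq:tails}).

The right side of (\ref{eq:err}) is thus at most $e^{CN-T}$, where $C$ does not depend on $C_0$. For $C_0$ large, this is at most $(\eta/1000)^2$.
\end{proof}

\subsection{Estimating the kernel}

The weights $w_{x,s}$ can have exponentially large variance, so we do not simulate them. A second change of measure removes them.

\begin{lemma}\label{lem:kernel}
Evaluating $k(x,x')=\langle\psi_x,\psi_{x'}\rangle/(g(x)g(x'))$ is efficient. It suffices to know $x$ and $x'$ within distance $1/\poly(N,1/\delta)$.
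\end{lemma}

\begin{proof}
Fix $s$ and condition on everything up to time $0$, on the event $E_{x,s}\cap E_{x',s}$. Let $(Y,u)$ and $(Y',u')$ be the steered processes for $x$ and $x'$. Then $\|u_t\|,\|u'_t\|\le2$, and
\[
w_{x,s}w_{x',s}=\tilde w\,\exp\Big(\frac12\int_0^su_t\cdot u'_t\,dt\Big),
\]
where $\tilde w$ is the weight formed from $u+u'$. Under $\tilde w\,d\Pr$, the process $\tilde B_t=B_t-\int_0^t(u+u')/\sqrt2$ is a Brownian motion, and
\begin{equation}\label{eq:three}
\begin{aligned}
dZ&=(-\nabla V(Z)+u+u')\,dt+\sqrt2\,d\tilde B,\\
dY&=(-\nabla V(Y)+u')\,dt+\sqrt2\,d\tilde B,\\
dY'&=(-\nabla V(Y')+u)\,dt+\sqrt2\,d\tilde B.
\end{aligned}
\end{equation}
Here still $u=(Y-Z)/(s-t)$ and $u'=(Y'-Z)/(s-t)$.

Consider the following experiment. Choose $s$ uniformly in $[1,T]$, and generate $\zeta,Z_0,X_0^x,X_0^{x'}$. If $E_{x,s}\cap E_{x',s}$ fails, set $\Theta=0$. Otherwise solve (\ref{eq:three}) and set
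\[
\Theta=\frac{T-1}{g(x)g(x')g(\zeta)^2}\exp\Big(2s+\frac12\int_0^su_t\cdot u'_t\,dt\Big).
\]
We have shown that $\E\Theta=k(x,x')$. The exponent is at most $4s\le\Delta_x+\Delta_{x'}+8$. So (\ref{eq:moment}) and Cauchy--Schwarz give $\E\Theta^2\le e^{24}T^2N^{64}$. As in Lemma \ref{lem:sim}(c), we can clip and average. It therefore suffices, for any $\delta_1$, to decide the two events and compute $\ln\Theta$ within $O(\delta_1)$, with failure probability $O(\delta_1)$, in time $\poly(N,1/\delta,1/\delta_1)$.

Lemma \ref{lem:sim} supplies the three values of $D$ and the three starting points. Since $s$ is uniform and independent of $\Delta_x$ and $\Delta_{x'}$, an error of $\delta_1$ in these distances affects the events with probability $O(\delta_1)$.

Stopping the integral at $s-\delta_1$ changes it by at most $4\delta_1$. On $[0,s-\delta_1]$, the drift of (\ref{eq:three}) is the negative gradient of a convex function plus a linear map of norm at most $4/(s-t)$. So (\ref{eq:euler}) holds with
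\[
e^{\int\beta}\le(T/\delta_1)^4.
\]
On this interval and on a ball of polynomial radius, the drift has a polynomial Lipschitz constant in time and space. The exact solution stays in such a ball with high probability, because $u$ and $u'$ are bounded. The proof of Lemma \ref{lem:sim}(b) now approximates the solution, and hence $u$, $u'$ and the integral, to any inverse polynomial accuracy. Errors in $x$ and $x'$ enter only through the initial term of (\ref{eq:euler}) and the $1$-Lipschitz function $D$.
\end{proof}

\subsection{Accuracy of the test}

\begin{proof}[Proof of Theorem \ref{thm:test}]
We first analyze the test with exact samples. For $F\in L^2(\mu)$, let
\[
Q(F)=\E_\mu(F\,P_1F)-(\E_\mu F)^2-\theta\,\E_\mu F^2,
\]
and let $A=\E S$. The factor $g(x_i)^{-2}$ converts $\nu$ back into $\mu/\Gamma$, so
\[
\langle h,Ah\rangle=Q(\Psi h)/\Gamma\qquad\text{for all }h\in\HH.
\]

If $\lambda\ge1+4\eta$, then $Q(F)\le e^{-\lambda}\Var_\mu(F)-\theta\,\E_\mu F^2\le0$. So $A\preceq0$.

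If $\lambda\le1+3\eta$, then $Q(\varphi)=e^{-\lambda}-\theta\ge\eta/15$. The form $Q$ has norm at most $1$, so Lemma \ref{lem:rep} gives $Q(\Psi\Phi)\ge\eta/20$. With Lemma \ref{lem:depth},
\[
\sup_{\|h\|\le1}\langle h,Ah\rangle\ge\frac{\eta}{20\,\Gamma\|\Phi\|^2}\ge\gamma.
\]

Next we bound the variance. Since $P_1$ preserves $\mu$,
\begin{equation}\label{eq:ratio}
\E\frac{g(y_i)^2}{g(x_i)^2}=\frac{\E_\mu P_1(g^2)}{\Gamma}=1,\qquad
\E\frac{g(z_i)^2}{g(x_i)^2}=\Gamma\cdot\E_\nu g^{-2}=1.
\end{equation}
By Corollary \ref{cor:norm}, the $i$th summand of $S$ has Hilbert--Schmidt norm at most
\[
e^{12}N^{32}\,\frac{g(x_i)+g(y_i)+g(z_i)}{g(x_i)}.
\]
The summands are independent, so $\E\|S-A\|_{HS}^2\le9e^{24}N^{64}/m$. By the choice of $m$, we have $\|S-A\|\le\gamma/4$ with probability at least $0.99$. In that case any estimate within $\gamma/8$ in Step 2 gives the correct answer.

It remains to implement the test. List the sampled points as $p_1,\dots,p_{3m}$. Let $G$ be the Gram matrix with entries $k(p_i,p_j)$, so that $\|G\|\le\poly(N)$. Write
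\[
S=\sum_{i,j}W_{ij}\,\frac{\psi_{p_i}}{g(p_i)}\otimes\frac{\psi_{p_j}}{g(p_j)}.
\]
The matrix $W$ is symmetric. Its nonzero entries are $-\theta/m$, $g(y_i)/(2mg(x_i))$ and $-g(z_i)/(2mg(x_i))$. By (\ref{eq:ratio}), $\E\|W\|_{HS}^2\le2/m$, so $\|W\|\le1$ with probability at least $0.99$.

The nonzero eigenvalues of $S$ are those of the $3m\times3m$ matrix $G^{1/2}WG^{1/2}$. For positive semidefinite matrices, $\|G^{1/2}-\tilde G^{1/2}\|\le\|G-\tilde G\|^{1/2}$. So it is enough to estimate the entries of $G$ and $W$ within $1/\poly(N)$, and to project the estimate of $G$ onto the positive semidefinite cone.

By Lemmas \ref{lem:sim} and \ref{lem:nu}, the points we generate can be coupled with exact ones. With probability at least $0.99$, the $x_i$ and $z_i$ agree, the $y_i$ agree to any prescribed inverse polynomial accuracy, and all points have norm $\poly(N)$. Lemmas \ref{lem:sim}(c) and \ref{lem:kernel} then give all the entries for the exact points, with probability at least $0.99$. The total failure probability is less than $1/10$.
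\end{proof}

\subsection{Reduction to regular measures}\label{sec:reduction}

The example in the introduction shows that removing a region of tiny measure can change the gap noticeably. The next lemma shows that a ball of polynomial radius nevertheless determines the gap accurately. Expectations and norms in it are with respect to $\pi_f$.

\begin{lemma}\label{lem:trunc}
Let $f$ be logconcave, with $\E\|x\|^2\le3n$, $f(0)\ge e^{-C_1n}\sup f$ and $\lambda=\lambda(\pi_f)\le2$. Let $\kappa\le1/10$ and $\rho=Cn/\kappa^2$, where $C$ is large in terms of $C_1$. Then there is a locally Lipschitz function $h$, vanishing outside $2\rho B_n$, such that $0<\E h^2<\infty$ and
\[
\E\|\nabla h\|^2\le(\lambda+O(\kappa))\,\E h^2,\qquad(\E h)^2\le2\kappa^2\,\E h^2.
\]
\end{lemma}

\begin{proof}
By Markov's inequality, $\pi_f(\|x\|>\kappa\rho)\le\kappa^2$. Choose $F$ with $\E F=0$, $\E F^2=1$ and $\E\|\nabla F\|^2\le\lambda+\kappa$. Choose radial cutoffs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $\rho B_n$, $\chi_1=0$ outside $2\rho B_n$, and $\|\nabla\chi_1\|^2+\|\nabla\chi_2\|^2\le3/\rho^2$. Put $h_i=\chi_iF$. Then
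\[
\E h_1^2+\E h_2^2=1,\qquad\E\|\nabla h_1\|^2+\E\|\nabla h_2\|^2\le\lambda+2\kappa,\qquad|\E h_i|\le\kappa.
\]
The Poincar\'e inequality gives $\E\|\nabla h_i\|^2\ge\lambda(\E h_i^2-\kappa^2)$ for both $i$. So an index with $\E h_i^2\ge1/2$ satisfies $\E\|\nabla h_i\|^2\le\Lambda\,\E h_i^2$, where $\Lambda=\lambda+O(\kappa)$. If this index is $1$, take $h=h_1$.

Suppose it is $2$, and write $f=e^{-U}$. We claim that some $x_1$ of norm $\rho$ has
\[
U(x_1)\le U(0)+2\sqrt\Lambda\,\rho+n.
\]
If not, convexity shows that on every ray from the origin, the radial density $q(t)=t^{n-1}e^{-U}$ decays at rate at least $\beta=2\sqrt\Lambda+1/\rho$ for $t\ge\rho$. Thus $\int_t^\infty q\le q(t)/\beta$ there. As $h_2$ vanishes on $\rho B_n$, Fubini's theorem gives $\int h_2^2q\le(2/\beta)\int|h_2h_2'|q$ on each ray. Hence $\E\|\nabla h_2\|^2\ge(\beta^2/4)\,\E h_2^2>\Lambda\,\E h_2^2$, a contradiction.

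Now let $\alpha=(\sqrt\Lambda+\kappa)/(1-3\kappa)$ and
\[
h(x)=\exp\Big(\alpha\big((1-\kappa)\rho-\|x-x_1\|\big)_+\Big)-1.
\]
This function vanishes on $\kappa\rho B_n$ and outside $2\rho B_n$. So $(\E h)^2\le\kappa^2\,\E h^2$.

The map $x\mapsto(1-\kappa)x_1+\kappa x$ sends $\rho B_n$ into $x_1+2\kappa\rho B_n$. By convexity, it increases $U$ by at most $2\sqrt\Lambda\rho+(C_1+1)n$. On its image, $h+1\ge e^{\alpha(1-3\kappa)\rho}$. Therefore
\[
\E(h+1)^2\ge\tfrac12\kappa^n\exp\big(2\kappa\rho-(C_1+1)n\big)\ge\kappa^{-2}.
\]
It follows that $\|h\|\ge(1-\kappa)\|h+1\|$. Finally,
\[
\|\nabla h\|\le\alpha\|h+1\|\le\frac{\alpha}{1-\kappa}\|h\|,
\]
and $\alpha^2/(1-\kappa)^2=\lambda+O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Normalization.} Using Theorem \ref{thm:LV}, estimate the mean of $\pi_f$ within $1/20$ in the norm defined by its covariance, and estimate the covariance within a factor $1.1$. Translate and dilate so that the estimated mean is $0$ and $1\le\|\Cov(\pi_f)\|\le2$. Then $\E\|x\|^2\le3n$.

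An isotropic logconcave density is at least $e^{-Cn}$ times its maximum on $B_n/9$ \cite[Section 5]{LV07}. So we now know a ball around $0$ on which $f\ge e^{-Cn}\sup f$. Its radius is at least $e^{-\poly(n,\ell)}$, because the guarantee bounds the covariance from above and its determinant from below. We also have $c/n\le\lambda(\pi_f)\le1$. The upper bound comes from linear functions, and the lower bound is in \cite{KLS95,Bob99}.

\emph{Truncation and smoothing.} Take $\kappa=c\eps/n$ and $R=3\rho$ in Lemma \ref{lem:trunc}. Let $f_R$ be $f$ restricted to $RB_n$, and note that $\pi_f(RB_n)\ge1-\kappa^2$. For $h$ vanishing outside $2\rho B_n$, passing from $\pi_f$ to $\pi_{f_R}$ divides each of $\E h$, $\E h^2$ and $\E\|\nabla h\|^2$ by $\pi_f(RB_n)$. So Lemma \ref{lem:trunc} for $f$ gives $\lambda(\pi_{f_R})\le\lambda(\pi_f)+O(\kappa)\le2$. The lemma then applies to $f_R$ as well, and gives the reverse inequality. Hence
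\[
(1-\eps/4)\lambda(\pi_f)\le\lambda(\pi_{f_R})\le(1+\eps/4)\lambda(\pi_f).
\]
By Theorem \ref{thm:KP}, $\lambda(\pi_{f_R})/(1+\eps/4)\le\lambda(\mu_*)\le\lambda(\pi_{f_R})\le2$.

\emph{Search.} For $c/n\le a^2\le2$, the law of $aX$ is $N$-regular and has gap $\lambda(\mu_*)/a^2$. The required samplers come from Theorem \ref{thm:LV}. Indeed, the ball found above provides a guarantee of size $\poly(N,\ell,\|y\|)$ for each $\pi_y$.

Initially $\lambda(\mu_*)/a^2\ge1+\eta$, if $c$ is small enough. A correct answer {\sc large} implies $\lambda(\mu_*)/a^2>1+3\eta\ge(1+\eta)^2$. So the hypothesis of Theorem \ref{thm:test} holds again in the next round, and $a^2$ stays below $2$. The search therefore ends within $O(\eta^{-1}\log(2n))$ rounds. With probability at least $9/10$ all majority votes are correct, and then the final value satisfies
\[
1+\eta\le\lambda(\mu_*)/a^2\le1+4\eta.
\]
Since $4\eta\le\eps/4$, the output has relative error at most $\eps$. Including the normalization, the success probability is at least $3/4$. The median of $O(\log(2/p))$ independent runs succeeds with probability $1-p$.
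\end{proof}

\section{Concluding remarks}
\begin{enumerate}
\item Much of the large exponent comes from the crude Lipschitz bound behind (\ref{eq:moment}) and from estimating each kernel entry separately. It would be interesting to know how the true complexity compares with that of volume computation.
\item Our proof handles only the first nonzero eigenvalue. Theorem \ref{thm:iso} needs the tilt to be weaker than the gap, while higher eigenfunctions call for a stronger tilt.
\item Can the Cheeger constant or the log-Sobolev constant of a convex body be approximated within $1+\eps$ in polynomial time? Neither is an eigenvalue of a linear operator, so the method does not apply directly.
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{ATW06} M. Arnaudon, A. Thalmaier and F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130, 2006.
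\bibitem{BGL14} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BK26} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.
\bibitem{BBM11} N. Bhatnagar, A. Bogdanov and E. Mossel. The computational complexity of estimating convergence time. arXiv:1007.0089.
\bibitem{BKL26} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.
\bibitem{Bob99} S. Bobkov. Isoperimetric and analytic inequalities for log-concave probability measures. \emph{Ann. Probab.} 27, 1999.
\bibitem{BL97} S. Bobkov and M. Ledoux. Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{Caf00} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.
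\bibitem{CG22} P. Cattiaux and A. Guillin. Functional inequalities for perturbed measures with applications to log-concave measures and to some Bayesian problems. \emph{Bernoulli} 28, 2022.
\bibitem{CV14} B. Cousins and S. Vempala. A cubic algorithm for computing Gaussian volume. \emph{SODA}, 2014.
\bibitem{Dal17} A. Dalalyan. Theoretical guarantees for approximate sampling from smooth and log-concave densities. \emph{J. R. Stat. Soc. B} 79, 2017.
\bibitem{DFK91} M. Dyer, A. Frieze and R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{J. ACM} 38, 1991.
\bibitem{GS04} P. Guerini and A. Savo. Eigenvalue and gap estimates for the Laplacian acting on $p$-forms. \emph{Trans. Amer. Math. Soc.} 356, 2004.
\bibitem{HS94} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.
\bibitem{KLS95} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.
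\bibitem{KP21} B. Klartag and E. Putterman. Spectral monotonicity under Gaussian convolution. arXiv:2107.09496.
\bibitem{Lee25} E. Lee. A quantum analogue of convex optimization. arXiv:2510.02151.
\bibitem{LP16} D. Levin and Y. Peres. Estimating the spectral gap of a reversible Markov chain from a short trajectory. arXiv:1612.05330.
\bibitem{LV06} L. Lov\'asz and S. Vempala. Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. \emph{FOCS}, 2006.
\bibitem{LV07} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.
\bibitem{Mil26} E. Milman. Presenting a simple proof of the KLS theorem via the moment map. arXiv:2612.30976.
\bibitem{PBLRS20} L. Pillaud-Vivien, F. Bach, T. Leli\`evre, A. Rudi and G. Stoltz. Statistical estimation of the Poincar\'e constant and application to sampling multimodal distributions. arXiv:1910.14564.
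\bibitem{QHK19} Q. Qin, J. Hobert and K. Khare. Estimating the spectral gap of a trace-class Markov operator. arXiv:1704.00850.
\bibitem{SZ26} Z. Song and X. Zhang. An $O(1)$ bound for the KLS constant. arXiv:2610.01447.
\bibitem{TV77} G. Torrie and J. Valleau. Nonphysical sampling distributions in Monte Carlo free-energy estimation: umbrella sampling. \emph{J. Comput. Phys.} 23, 1977.
\bibitem{Wang97} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.
\end{thebibliography}

\end{document}
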